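\documentclass[12pt]{amsart}

\usepackage{amsfonts,amssymb,amsthm,amsmath}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\W}{\mathfrak{W}_{d,k}}
\newcommand{\T}{\mathfrak{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\inprod}[2]{\left\langle #1, #2 \right\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Projections of arbitrary distributions]{Projections of arbitrary
distributions:\\ A uniform Dvoretzky theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dvoretzky's theorem describes the support of a projection, and theorems on
Gaussian marginals describe its bulk. This paper proves a single statement
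which contains both and controls all the tails in between. Let $X$ be any
random vector in $\R^d$ with $|X|\le\sqrt d$, and suppose that
$d\ge(C/\epsilon)^{k+6}$. Then most orthonormal $k$-frames are within
$\epsilon$ of a frame $\theta$ whose marginal $X_\theta$ can be coupled with a
rotation-invariant vector $Y$ so that
$|X_\theta-Y|\le\epsilon(\sqrt k+|X_\theta|)$ with probability one. No
convexity, covariance or thin-shell assumption is made, and the exponent $k+6$
cannot be lowered below $k$. The theorem implies Dvoretzky's theorem with
polynomial dependence on $\epsilon$, as well as E.\ Meckes's sharp threshold
$\frac{2\log(d)}{\log(\log(d))}$ for Gaussian marginals. A second theorem
extends V.\ Milman's estimate for random projections from convex bodies to
arbitrary bounded measures, in the $\infty$-Wasserstein distance.
\end{abstract}

\maketitle

\section{Introduction}

Two classical groups of results say that projections of high-dimensional
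objects are round. The first begins with the theorem of Dvoretzky \cite{Dvo}
and its proof by V.\ Milman \cite{Mil}: every convex body in $\R^d$ has a
$k$-dimensional projection which is $\epsilon$-close to a Euclidean ball, if
$k\le c(\epsilon)\log(d)$. The dependence on $\epsilon$ was a long-standing
problem, until Klartag and Moshe \cite{KM} recently showed that
$d\ge(C/\epsilon)^{(k+1)/2}|\log(\epsilon)|$ is enough. The second group begins
with Sudakov \cite{Sud} and Diaconis and Freedman \cite{DF}, and includes
Klartag's central limit theorem for convex sets \cite{Kla1}: under moment
assumptions, most low-dimensional marginals of a probability measure are nearly
Gaussian. E.\ Meckes \cite{Mec} found the exact range
$k<\frac{2\log(d)}{\log(\log(d))}$ in which this holds for the
bounded-Lipschitz distance, and presented her result as a measure-theoretic
Dvoretzky theorem.

The link between the two groups is an analogy rather than an implication. A
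weak metric ignores sets of small probability, and so says nothing about the
shape of the support; a theorem about supports says nothing about where the mass
lies. The distance which plays the same role for measures as the Hausdorff
distance does for sets is the $\infty$-Wasserstein distance $W_\infty$, in which
{\em every} particle of mass must be moved by only a small amount. It is natural
to ask whether an arbitrary bounded measure has marginals which are round in
this uniform sense, and if so, in what dimension.

The closest earlier work is that of Klartag \cite{Kla2}, who took up a
suggestion of Gromov \cite[Section 1.2.F]{Gro}. He showed that if
$d\ge(C/\epsilon)^{Ck}$, then any measure which does not put too much mass on
subspaces has a nearly radial $k$-dimensional marginal. Here ``nearly radial''
means that on each spherical shell of mass at least $\epsilon$, the angular
distribution is $\epsilon$-close to uniform in the Kantorovich distance $W_1$.
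This again leaves out the tails and the support. Klartag remarks that his
method does not seem to apply to $W_\infty$, and he asks for the best constant
in the exponent, possibly for other notions of approximate radial symmetry.

In this paper the uniform statement is proved for all bounded measures, with the
best constant in front of $k$ in the exponent. The error bound is fine enough to
see the bulk and the support at the same time, even when they live on very
different scales. As a result, the theorems of Dvoretzky and of Meckes both
follow from it.

\medskip

The notation of \cite{Mec} is used where possible. Write $\W$ for the set of
orthonormal $k$-frames $\theta=(\theta_1,\ldots,\theta_k)$ in $\R^d$, regarded
as $k\times d$ matrices, with the Hilbert--Schmidt metric
$\rho(\theta,\theta')=\|\theta-\theta'\|_{HS}$ and the Haar probability measure
$\P_{d,k}$. For a random vector $X\in\R^d$ and a fixed $\theta\in\W$, the
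corresponding marginal is
\[X_\theta:=\big(\inprod{X}{\theta_1},\ldots,\inprod{X}{\theta_k}\big).\]
For random vectors $\xi,\zeta$ (or their laws), $W_1(\xi,\zeta)$ and
$W_\infty(\xi,\zeta)$ are the least values of $\E|\xi-\zeta|$ and of
$\operatorname{ess\,sup}|\xi-\zeta|$ over all couplings. The Hausdorff distance
is $d_H$, and $B_2^k$ is the Euclidean unit ball of $\R^k$. The letters $c$ and
$C$ stand for positive universal constants, whose values may change from line to
line.

\begin{thm}\label{main}
Let $k\ge2$, $0<\epsilon<1$ and $d\ge(C/\epsilon)^{k+6}$. Let $X$ be any random
vector in $\R^d$ with $|X|\le\sqrt d$. Let $\T_\epsilon$ be the set of
$\theta\in\W$ for which $X_\theta$ can be coupled with some rotation-invariant
random vector $Y\in\R^k$ in such a way that
\begin{equation}\label{coupling}
|X_\theta-Y|\le\epsilon\big(\sqrt k+|X_\theta|\big)\qquad\text{almost surely.}
\end{equation}
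Then $\T_\epsilon$ is not empty, and
\[\P_{d,k}\big[\theta:\rho(\theta,\T_\epsilon)>\epsilon\big]\le
Ce^{-cd\epsilon^2}.\]
\end{thm}

When $X$ is isotropic, $\E|X_\theta|^2=k$, so \eqref{coupling} is a relative
error of order $\epsilon$, from the bulk of the distribution out to the edge of
its support. The first consequence is an affine-invariant statement, which needs
no normalization.

\begin{cor}\label{affine}
Let $k,\epsilon,d$ be as in Theorem \ref{main}, and let $X$ be a bounded random
vector whose support spans $\R^d$. Then there are a linear map $A:\R^d\to\R^k$
and a rotation-invariant random vector $Y$ such that
\[\operatorname{ess\,sup}|AX|=1\qquad\text{and}\qquad
W_\infty(AX,Y)\le2\epsilon.\]
\end{cor}

\noindent{\bf Remark:} It follows that for any unit vectors $\xi,\xi'\in\R^k$
and {\em every} $p\in(0,1)$, the $p$-quantiles of $\inprod{AX}{\xi}$ and
$\inprod{AX}{\xi'}$ differ by at most $4\epsilon$. If $X$ is uniform on a convex
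body $K$, the limiting case $p\to1$ gives
$(1-4\epsilon)B_2^k\subseteq AK\subseteq B_2^k$. This is Dvoretzky's theorem,
with the optimal order $k\approx\log(d)/\log(1/\epsilon)$ first obtained in
\cite{KM}. (For the convex hull alone, the exponent of \cite{KM} is about half
of ours. For measures it cannot be halved, as will be seen below.)

\begin{cor}\label{gauss}
Let $2\le k<d$ and $0\le\sigma\le1$, and let $Z$ be a standard Gaussian vector
in $\R^k$. If $X$ is a random vector in $\R^d$ with $\E\inprod{X}{\xi}^2\le1$
for all $\xi\in\s^{d-1}$, then
\[\int W_1(X_\theta,\sigma Z)\,d\P_{d,k}(\theta)\le
C\sqrt k\,d^{-\frac1{k+6}}+2\sqrt{\frac kd}\;\E\big||X|-\sigma\sqrt d\big|.\]
\end{cor}

\noindent{\bf Remark:} The first term tends to zero if
$k\le b\frac{\log(d)}{\log(\log(d))}$ with $b<2$, and the second does so under
the thin-shell assumption of \cite{Mec}. Since $W_1$ dominates the
bounded-Lipschitz distance, this is the threshold of \cite{Mec}, with its sharp
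constant (see Reeves \cite{Ree} for earlier Wasserstein bounds). The corollary is
included to show that Theorem \ref{main} contains that result. Both thresholds
come from the one condition $d\approx\epsilon^{-k}$: Dvoretzky's theorem needs
$\epsilon$ to be a small constant, while weak convergence needs
$\epsilon\ll k^{-1/2}$.

\medskip

Theorem \ref{main} requires a small perturbation of a random frame. The next
result describes the random frame itself. For a bounded set $T\subseteq\R^d$, let
$w(T):=\E\sup_{x\in T}\inprod{g}{x}$, where $g$ is a standard Gaussian vector.

\begin{thm}\label{random}
Let $1\le k<d$, and let $X$ be any random vector in $\R^d$ with $|X|\le\sqrt d$.
Let $T$ be the support of $X/\sqrt d$, and let $w=w(T)$. There is a
rotation-invariant random vector $Y\in\R^k$, not depending on $\theta$, such
that for all $t>0$,
\begin{align*}
\P_{d,k}\Big[\theta:d_H\big(\operatorname{supp}(X_\theta),wB_2^k\big)>
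C\sqrt k+t\Big]&\le Ce^{-ct^2},\\
\P_{d,k}\Big[\theta:W_\infty(X_\theta,Y)>C\sqrt{k+\log(2+w)}+t\Big]&\le
Ce^{-ct^2}.
\end{align*}
\end{thm}

Thus a typical marginal is uniformly round, up to $\epsilon$ times its radius,
once $k+\log(2+w)\le c\epsilon^2w^2$. Here $w^2$ is Milman's critical dimension
\cite{Mil}, and $\epsilon^2$ is the dependence found for convex bodies by Gordon
\cite{Gor} and Schechtman \cite{Sch}. Geometric assumptions on the support
therefore improve the dimension just as they do for norms. For example, suppose
that $B_2^d$ is the centered ellipsoid of least volume containing $T$, and that
the norm $\xi\mapsto\max_{x\in T}|\inprod{\xi}{x}|$ has a bounded cotype $q$
constant. Then $w$ is at least of order $d^{1/q}$ by Figiel, Lindenstrauss and
Milman \cite{FLM}, and every measure with support $T$ has uniformly round
marginals of dimension of order $\epsilon^2d^{2/q}$. For sets, the qualitative
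fact that convexity can be dropped is not new (cf.\ \cite[Section 1.2]{Gro}): it
follows from the convex case in one more dimension. That argument gives an error
of order $\sqrt k+w^{1/2}k^{1/4}$ in place of $\sqrt k$.

\subsection{Sharpness}

Let $X$ take the value $\sqrt d\,e_i$ with probability proportional to $3^{-i}$,
for $1\le i\le d$. We claim that if $\T_\epsilon$ is not empty, then
\[d\ge(24\epsilon)^{-k}.\]
We may assume that $\epsilon<\frac1{24}$. Let $\theta\in\T_\epsilon$, let
$y_1,\ldots,y_d$ be the projections of the points $\sqrt d\,e_i$, and let
$R=\max_i|y_i|$. Since $\sum_i|y_i|^2=dk$, we have $R\ge\sqrt k$, and so
$|X_\theta-Y|\le\delta:=2\epsilon R$ almost surely.

Let $r\in[R/4,R/2]$, and suppose that the support of $Y$ contains no sphere with
radius in $[r-2\delta,r+2\delta]$. Then the events $\{|Y|>r\}$ and
$\{|X_\theta|>r\}$ agree almost surely, and have positive probability.
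Conditionally on them, $X_\theta$ takes a single value $y$, with $|y|>\delta$,
with probability at least $\frac23$. But $Y$ is still rotation-invariant, so it
is within $\delta$ of $y$ with probability at most $\frac12$, a contradiction.
Hence every point of the annulus $\{R/4\le|y|\le R/2\}$ is within $3\delta$ of
some $y_i$. Comparing volumes gives $d(3\delta)^k\ge(R/4)^k$, which is the
claim. The same argument applies to Corollary \ref{affine}.

The dimension needed in Theorem \ref{main} and Corollary \ref{affine} is
therefore $\epsilon^{-(1+o(1))k}$ as $k\to\infty$ and $\epsilon\to0$. For fixed
$k$, the exact exponent, which lies between $k$ and $k+6$, is not determined
here.

The perturbation of the frame cannot be omitted. If $X\equiv\sqrt d\,e_1$, then
taking expectations in \eqref{coupling} gives
$|X_\theta|\le\frac{\epsilon}{1-\epsilon}\sqrt k$, which fails for most $\theta$
when $\epsilon$ is small. This example also shows that the term $\sqrt k$ in
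Theorem \ref{random} is necessary.

\subsection{Acknowledgements}
The proof of Theorem \ref{main} is indebted to Klartag and Moshe \cite{KM}. They
introduced the ideas of sampling the operator from a law adapted to the object,
of using the Brunn--Minkowski inequality in the space of operators, and of
balancing several constraints against each other. Here the law is a Gibbs
measure balanced by a fixed point theorem, and masses of small cells are compared
by rearrangement. The proof of Theorem \ref{random} follows Schechtman's
chaining approach \cite{Sch} and uses the interpolation argument of Maurey and
Pisier \cite{Pis}.

\section{Proofs}

Most of this section concerns Theorem \ref{main}. The plan is to find a matrix
$A$, close to a Gaussian matrix, for which the image of $X$ has an almost
decreasing density: a small cell is never much denser than a cell slightly closer
to the origin, in whatever direction. A deterministic argument then produces the
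coupling. We begin with the tools which are taken from the literature.

Write $U^t$ for the closed $t$-neighborhood of a set $U$. Strassen's theorem
\cite{Str} says that $W_\infty(\nu,\nu')\le t$ if and only if
$\nu(U)\le\nu'(U^t)$ for all closed sets $U$. Pr\'ekopa's theorem \cite{Pre} says
that integrating out some of the variables of a log-concave function gives a
log-concave function. Caffarelli's theorem \cite{Caf} says that a probability
measure with a log-concave density relative to the standard Gaussian measure is
the image of that Gaussian measure under a $1$-Lipschitz gradient of a convex
function. If $k<d$ and $F$ is $1$-Lipschitz on $\W$ with mean or median $m$, then
(see \cite[Chapter 6]{MS})
\begin{equation}\label{conc}
\P_{d,k}\big[|F-m|>t\big]\le Ce^{-cdt^2}.
\end{equation}
The last tool is the following inequality \cite{Rog,BLL}, in which $f^*$ is the
symmetric decreasing rearrangement of $f$.

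\begin{thm}[Rogers; Brascamp, Lieb and Luttinger]\label{bll}
Let $x_1,\ldots,x_m$ be nonzero vectors in $\R^d$, and let $f_1,\ldots,f_m$ be
nonnegative Borel functions on $\R^k$ which vanish at infinity. Then
\[\int_{\R^{k\times d}}\prod_{j=1}^mf_j(Ax_j)\,dA\le
\int_{\R^{k\times d}}\prod_{j=1}^mf_j^*(Ax_j)\,dA.\]
\end{thm}

Let $\gamma$ be the standard Gaussian measure on $\R^{k\times d}$. Given a
probability measure $\mu$ on $\R^d$, write $\nu_A$ for its image under the matrix
$A$, and for a Borel function $V:\R^k\to[0,\infty)$ put
\[\cZ(V):=\int\exp\left(-\int V\,d\nu_A\right)d\gamma(A).\]
A function on $\R^k$ will be called {\em radially increasing} if it is a
nondecreasing function of $|y|$.

\begin{lemma}\label{rearr}
Let $\mu$ be supported on finitely many nonzero points, and let $V_0\ge0$ be
radially increasing. Let $\psi,\tilde\psi:\R^k\to[0,a]$ be Borel functions equal
to $a$ outside a bounded set. Suppose that $\tilde\psi$ is radially increasing,
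and that $\vol\{\psi<z\}\le\vol\{\tilde\psi<z\}$ for $0<z\le a$. Then
$\cZ(V_0+v\psi)\le\cZ(V_0+v\tilde\psi)$ for every $v\ge0$.
\end{lemma}

\begin{proof}
The density of $\gamma$ is proportional to $\prod_le^{-|Ae_l|^2/2}$. An atom $x$
of mass $q$ contributes the factors $e^{-qV_0(Ax)}$ and $e^{-qv\psi(Ax)}$. Write
$e^{-qV_0}$ as a nonnegative constant plus a symmetric decreasing function
vanishing at infinity, and write $e^{-qv\psi}=e^{-qva}+f$. By hypothesis,
$f^*\le e^{-qv\tilde\psi}-e^{-qva}$ almost everywhere. Expand the product, apply
Theorem \ref{bll} to each term, and sum again.
\end{proof}

Next come two deterministic lemmas. Let $k\ge2$, let $\lambda$ be the uniform
probability measure on $\s^{k-1}$, and let $\omega_k=\vol(B_2^k)$.

\begin{lemma}\label{sphere}
If $g$ is a probability density with respect to $\lambda$ and
$\sup g\le(1+\kappa)\inf g$, then $W_\infty(g\lambda,\lambda)\le4\kappa$.
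\end{lemma}

\begin{proof}
We may assume that $\kappa\le\frac12$. Let $U\subseteq\s^{k-1}$ be closed and
nonempty, and let $m=\min\{\lambda(U),1-\lambda(U)\}$. Since $|g-1|\le\kappa$, we
have $\int_Ug\,d\lambda\le\lambda(U)+\kappa m$. Let $F(a)$ be the measure of a cap
of geodesic radius $a$. As $F'$ is nondecreasing on $[0,\frac\pi2]$ and symmetric
about $\frac\pi2$, we have $F'\ge\frac2\pi\min\{F,1-F\}$. Choose $a$ with
$F(a)=\lambda(U)$. As long as $F(a)\le F\le F(a)+\kappa m$, it follows that
$F'\ge m/\pi$. By the spherical isoperimetric inequality,
$\lambda(U^{\pi\kappa})\ge F(a+\pi\kappa)\ge\lambda(U)+\kappa m$, and Strassen's
theorem applies.
\end{proof}

Fix $0<\eta\le\frac12$. For integers $j\ge k$ define
\[u_j=\sqrt k\,e^{j\eta/k},\qquad r_j=u_j-\sqrt k,\qquad
\Delta_j=r_{j+1}-r_j,\qquad\delta_j=\frac{\eta u_j}{r_j},\]
and let $S_j$ be the shell $\{r_j\le|y|<r_{j+1}\}$. Then
\[r_k\le2\eta\sqrt k,\qquad\frac{\eta u_j}k\le\Delta_j\le\frac{2\eta u_j}k,
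\qquad\eta\le\delta_j\le2.\]
Partition $\s^{k-1}$ into the Voronoi regions of a maximal $\delta_j$-separated
set. Each region has diameter at most $2\delta_j$ and contains a cap of Euclidean
radius $\delta_j/2$, whose measure is at least $\frac12(\delta_j/4)^{k-1}$
(see \cite[Lecture 2]{Bal}). The cones over these regions cut $S_j$ into pieces,
which will be called {\em cells}. There are at most $2(4/\eta)^{k-1}$ cells $Q$
in $S_j$, and each of them satisfies
\begin{equation}\label{cell}
\operatorname{diam}(Q)\le C\eta u_j,\qquad
\vol(Q)\ge\tfrac12\Big(\frac{\delta_j}4\Big)^{k-1}k\omega_kr_j^{k-1}\Delta_j
\ge2\omega_k\Big(\frac{\eta u_j}4\Big)^k.
\end{equation}

\begin{lemma}\label{transport}
Let $\xi$ be a bounded random vector in $\R^k$ with law $\nu$. Suppose that for
all $i>k$ and all cells $Q\subseteq S_{i-1}$ and $Q'\subseteq S_{i+1}$,
\begin{equation}\label{monotone}
\frac{\nu(Q')}{\vol(Q')}\le(1+\eta)\frac{\nu(Q)}{\vol(Q)}.
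\end{equation}
Then $\xi$ can be coupled with a rotation-invariant $Y$ so that
$|\xi-Y|\le C\eta(\sqrt k+|\xi|)$ almost surely.
\end{lemma}

\begin{proof}
The mass is moved three times. First, send the mass of $\{|y|<r_k\}$ to the
origin, and spread the mass of each cell $Q\subseteq S_j$ uniformly over
$Q\cap r_j\s^{k-1}$. Let $m_j$ be the resulting angular density, with respect to
$\lambda$, on the sphere of radius $r_j$. Its values are the numbers
$\vol(S_j)\nu(Q)/\vol(Q)$. Put $b_j=\min m_j$. Since
$r_{j+3}/r_j\le1+6\delta_j/k$,
\[\frac{\vol(S_{j+2})}{\vol(S_j)}\le\Big(\frac{r_{j+3}}{r_j}\Big)^{k-1}
\frac{\Delta_{j+2}}{\Delta_j}\le e^{6\delta_j+\eta},\]
and so \eqref{monotone} gives $m_{j+2}\le(1+C\delta_j)b_j$ everywhere.

Second, define functions $\Phi_j$ on $\s^{k-1}$, equal to zero for large $j$, by
the downward recursion
\[\Phi_j=m_j-b_j+\min\{\Phi_{j+2},b_j\}.\]
Then $0\le\Phi_j\le m_j$. Simultaneously for all $j$, move the part of the mass
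with density $\Phi_j$ along rays, from radius $r_j$ to radius $r_{j-2}$ (or to
the origin, if $j<k+2$). Because $\Phi_j\le m_j$, no particle takes more than one
such step. The new angular density at radius $r_j$ is
\[m_j-\Phi_j+\Phi_{j+2}=\max\{b_j,\Phi_{j+2}\}\in\big[b_j,(1+C\delta_j)b_j\big].\]

Third, make the mass on each sphere uniform by Lemma \ref{sphere}. At radius
$r_j$ this moves particles by at most $C\delta_jr_j=C\eta u_j$.

The final measure is rotation-invariant. A particle which started in the central
ball has moved at most $2\eta\sqrt k$, and one which started at $y\in S_j$ has
moved at most $C\eta u_j\le C\eta(\sqrt k+|y|)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\eta=c\epsilon$ for a small constant $c$, and use the shells and cells
defined above. Choose a function $X'$ of $X$ which takes finitely many values, all
nonzero, with $|X'|\le\sqrt d$ and $|X-X'|\le\eta$. Let $\mu$ be the law of
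$X'/\sqrt d$, and let $q_0$ be the mass of its lightest atom. Let $L$ be the first
index with $r_L\ge2\sqrt d$, so that $k<L\le Ck\eta^{-1}\log(d)$, and let
$I=\{k+1,\ldots,L\}$. Set
\[\beta=\Big(\frac\eta{24}\Big)^k,\qquad t=4\log(d),\qquad
N=\frac{8kt}{\eta^2\beta},\qquad M=\frac{16LN}{q_0}.\]
Then $LN\le Ck^224^k\eta^{-k-3}\log^2(d)$. Given any universal $c_0>0$, the
hypothesis on $d$, with a large enough constant, therefore ensures that
\begin{equation}\label{budget}
LN\le c_0\eta^2d.
\end{equation}

\smallskip
\noindent{\em The random matrix.} For $i\in I$, consider the convex, radially
increasing function
\[\phi_i(y)=\max\big\{0,\;|y|-r_i,\;2|y|-r_i-2u_i\big\}.\]
For $v\in[0,M]^I$, let $V=\sum_iv_i\phi_i$, and let $\P_v$ be the probability
measure on $\R^{k\times d}$ given by
\[d\P_v(A)=\frac1{\cZ(V)}\exp\left(-\int V\,d\nu_A\right)d\gamma(A).\]
Its density with respect to $\gamma$ is log-concave, and is invariant under
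$A\mapsto RA$ for $R\in O(k)$. Define
\[p_i(v)=v_iu_i\,\E_v\,\nu_A\{r_i<|y|<2u_i\}.\]
The map which replaces each $v_i$ by the point of $[0,M]$ nearest to
$v_i+N-p_i(v)$ is continuous, so it has a fixed point by Brouwer's theorem. At a
fixed point no $v_i$ is zero, since $v_i=0$ gives $p_i=0<N$. Consequently, for
each $i\in I$,
\begin{equation}\label{balance}
\text{either }p_i=N,\qquad\text{or }p_i<N\text{ and }v_i=M.
\end{equation}
Fix this $v$. From now on $A$ has the law $\P_v$.

\smallskip
\noindent{\em The matrix $A$ is close to a Haar frame.} Let $0<|x|\le1$. By
Pr\'ekopa's theorem and rotation invariance, the density of $Ax$ is
$e^{-|y|^2/(2|x|^2)}$ times a radial log-concave function. It is thus of the form
$h(|y|)e^{-|y|^2/2}$, with $h$ nonincreasing. The density of $|Ax|$ at $s$,
divided by $e^{-(s-u_i)^2/2}$, is proportional to $s^{k-1}h(s)e^{-u_is}$. This is
nonincreasing for $s\ge u_i$, because $u_i^2\ge k$. So conditionally on
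$|Ax|>u_i$, and a fortiori conditionally on $|Ax|>r_i$, the variable $|Ax|$ is
stochastically dominated by $u_i+|g|$, where $g$ is a standard normal variable.
Given $|Ax|>r_i$, it therefore has mean at most $2u_i$, and it is less than
$2u_i$ with probability at least $\frac12$. Integrating over $x$ and using
\eqref{balance},
\begin{equation}\label{tail}
\E\,\nu_A\{|y|>r_i\}\le\frac{2N}{v_iu_i},\qquad
v_i\,\E\int_{|y|>r_i}|y|\,d\nu_A\le4N.
\end{equation}
Since $\inprod{y}{\nabla\phi_i(y)}\le2|y|\mathbf 1_{\{|y|>r_i\}}$ almost
everywhere, integration by parts gives
\[dk-\E\|A\|_{HS}^2=\E\int\inprod{y}{\nabla V(y)}d\nu_A(y)\le8LN.\]

By Caffarelli's theorem we may take $A=\Psi(G)$, where $G$ has law $\gamma$ and the
Jacobian $D\Psi$ is symmetric with eigenvalues in $[0,1]$. As $\E A=0$, Gaussian
integration by parts and the Gaussian Poincar\'e inequality give
\[\E\inprod{G}{A}=\E\tr D\Psi\ge\E\|D\Psi\|_{HS}^2\ge\E\|A\|_{HS}^2.\]
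Hence $\E\|A-G\|_{HS}^2\le dk-\E\|A\|_{HS}^2\le8LN$. The frame
$\Theta=(GG^T)^{-1/2}G$ is Haar distributed, and
\[\E\big\|d^{-1/2}G-\Theta\big\|_{HS}^2\le
\E\big\|d^{-1}GG^T-\mathrm{Id}\big\|_{HS}^2=\frac{k(k+1)}d\le\frac{LN}d.\]
By \eqref{budget} and Markov's inequality, with probability at least $\frac78$,
\begin{equation}\label{near}
\big\|d^{-1/2}A-\Theta\big\|_{HS}\le\eta.
\end{equation}

\smallskip
\noindent{\em Comparison of two cells.} Fix $i\in I$, and omit the index $i$ from
$\phi,v,u,r,\Delta$ and $p$. Fix cells $Q\subseteq S_{i-1}$ and
$Q'\subseteq S_{i+1}$. Note that $\phi=0$ on $Q$ and $\phi\ge\Delta$ on $Q'$. Since
$u_{i-1}^k=e^{-\eta}u^k$, both cells have volume at least
$\tau:=\omega_k(\eta u/4)^k$ by \eqref{cell}. Let $E\subseteq Q$ and
$E'\subseteq Q'$ be Borel sets of volume $\tau$.

The functions $\tilde\psi=\min\{\phi,\Delta\}$ and
$\psi=\tilde\psi+\Delta(\mathbf 1_E-\mathbf 1_{E'})$ have sublevel sets of equal
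volume, and $V_0=V-v\tilde\psi$ is nonnegative and radially increasing. Lemma
\ref{rearr} gives $\cZ(V+v\Delta(\mathbf 1_E-\mathbf 1_{E'}))\le\cZ(V)$, that is,
\begin{equation}\label{swap}
\E\exp\big[v\Delta\big(\nu_A(E')-\nu_A(E)\big)\big]\le1.
\end{equation}
This bounds the difference of the two masses on the scale $1/(v\Delta)$. To turn
it into a relative bound, we show that $\nu_A(E)$ is much larger than that scale.

For $s\in\R$, let
\[\phi^{s}(y)=\max\big\{0,\;|y|-r+s,\;2|y|-r-2u\big\},\qquad
F(s)=\log\cZ\big(V+v(\phi^s-\phi)\big).\]
Since $\phi^s(y)$ is jointly convex in $(s,y)$, Pr\'ekopa's theorem shows that $F$
is concave. Its derivative at zero is $-v\,\E\,\nu_A\{r<|y|<2u\}=-p/u$. Taking
$s=\beta u$, which is less than $r$, we obtain
\begin{equation}\label{concave}
F(s)\le F(0)-\beta p.
\end{equation}
Let $a=4u-r$ be the value of $\phi$ at radius $3u$, and this time put
\[\psi=\min\{\phi,a\}+a\mathbf 1_E,\qquad\tilde\psi=\min\{\phi^s,a\},\qquad
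V_0=V-v\min\{\phi,a\}.\]
For $0<z\le a$, the set $\{\phi<z\}$ is a ball of some radius $\ell\in(r,3u]$. The
set $\{\psi<z\}$ is this ball with $E$ removed, while $\{\tilde\psi<z\}$ contains
the open ball of radius $\ell-s$. Moreover,
\[\omega_k\ell^k-\omega_k(\ell-s)^k\le k\omega_k(3u)^{k-1}\beta u\le\tau,\]
so Lemma \ref{rearr} applies. The functions $\phi^s$ and $\phi$ agree for
$|y|\ge3u$ and are at most $a$ for $|y|\le3u$, so that
$V_0+v\tilde\psi=V+v(\phi^s-\phi)$. Thus $\cZ(V+va\mathbf 1_E)\le e^{F(s)}$. With
\eqref{concave} and $a\le4u$, this yields
\begin{equation}\label{hole}
\E\exp\big[-4uv\,\nu_A(E)\big]\le e^{-\beta p}.
\end{equation}

Now choose $E$ at random, so that each point of $Q$ lies in $E$ with probability
$\tau/\vol(Q)$. (Regard the range of $|y|^k$ on $Q$ as a circle, and take the
preimage of a uniformly random arc of the right length.) Choose $E'$ in the same
way. Write $f=\nu_A(Q)/\vol(Q)$ and $f'=\nu_A(Q')/\vol(Q')$. Averaging
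\eqref{swap} and \eqref{hole} over $E$ and $E'$ and using Jensen's inequality,
\[\E e^{v\Delta\tau(f'-f)}\le1,\qquad\E e^{-4uv\tau f}\le e^{-\beta p}.\]
Suppose that $p=N$. Since $\beta N/2\ge t$, Markov's inequality shows that with
probability at least $1-2e^{-t}$, both $v\Delta\tau(f'-f)\le t$ and
$4uv\tau f\ge\beta N/2$. In that case, as $\Delta\ge\eta u/k$,
\[f'-f\le\frac{kt}{\eta uv\tau}\le\frac{8kt}{\eta\beta N}\,f=\eta f,\]
which is \eqref{monotone} for this pair of cells.

\smallskip
\noindent{\em Conclusion.} There are at most $d$ indices in $I$ and at most $d$
cells in a shell. So outside an event of probability $2d^3e^{-t}=2/d$, the measure
$\nu_A$ satisfies \eqref{monotone} for every $i\in I$ with $p_i=N$. For any other
$i\in I$ we have $v_i=M$, and \eqref{tail} gives
\[\P\big[\nu_A\{|y|>r_i\}>0\big]\le\frac{2N}{Mq_0}=\frac1{8L}.\]
Outside an event of probability $\frac18$, the left side of \eqref{monotone}
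therefore vanishes for all of these indices. If \eqref{near} holds, then
$\|A\|_{op}\le2\sqrt d$, and it also vanishes for all $i>L$. Altogether, with
probability at least $\frac12$, \eqref{near} holds and $\nu_A$ satisfies the
hypothesis of Lemma \ref{transport}.

On this event, take the polar decomposition $d^{-1/2}A=H\theta$, with $H$ positive
definite and $\theta\in\W$. Since $\theta$ is the frame nearest to $d^{-1/2}A$, we
have $\|H-\mathrm{Id}\|_{HS}\le\eta$ and $\rho(\theta,\Theta)\le2\eta$. The measure
$\nu_A$ is the law of $HX'_\theta$, so Lemma \ref{transport} gives a
rotation-invariant $Y$ with
$|HX'_\theta-Y|\le C\eta(\sqrt k+|HX'_\theta|)$. Also
$|HX'_\theta-X'_\theta|\le\eta|X'_\theta|$ and $|X'_\theta-X_\theta|\le\eta$. If
the constant in $\eta=c\epsilon$ is small enough, it follows that
$\theta\in\T_\epsilon$ and $\rho(\theta,\Theta)\le\epsilon/2$. Thus $\T_\epsilon$
is not empty, and the $1$-Lipschitz function $\rho(\cdot,\T_\epsilon)$ has a median
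which is at most $\epsilon/2$. The theorem follows from \eqref{conc}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{affine}]
After a linear change of variables, $\sqrt dB_2^d$ is the centered ellipsoid of
least volume containing the support of $X$. By John's theorem (see
\cite[Lecture 3]{Bal}), the identity matrix is then a convex combination of matrices
$xx^T$, with $x$ in the support. Hence
$R:=\operatorname{ess\,sup}|X_\theta|\ge\sqrt k$ for every frame $\theta$. For
$\theta\in\T_\epsilon$, the right side of \eqref{coupling} is at most
$2\epsilon R$, and we take $A=\theta/R$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{gauss}]
Let $a=\E||X|-\sigma\sqrt d|$. Replacing $X$ by the nearest point of
$\sigma\sqrt dB_2^d$ preserves the hypothesis, does not increase $a$, and changes
the integral by at most $a\sqrt{k/d}$. So assume that $|X|\le\sqrt d$, and let
$\epsilon=Cd^{-1/(k+6)}$. We may assume that $\epsilon<1$, since
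$W_1(X_\theta,\sigma Z)\le2\sqrt k$ in any case.

If $\theta'\in\T_\epsilon$, with corresponding vector $Y$, then
$W_1(X_\theta,Y)\le\rho(\theta,\theta')+2\epsilon\sqrt k$. By rotation invariance,
$W_1(Y,\sigma Z)=W_1(|Y|,\sigma|Z|)$. The triangle inequality now gives
\[W_1(X_\theta,\sigma Z)\le2\rho(\theta,\T_\epsilon)+4\epsilon\sqrt k
+W_1\big(|X_\theta|,\sigma|Z|\big).\]
By Theorem \ref{main}, the first two terms have mean at most $C\epsilon\sqrt k$.

The last term is one-dimensional. Let $h=d^{-1/4}$, and let $U$ be uniform on
$[0,1]$ and independent of $X$. The function
$\theta\mapsto\P[|X_\theta|-hU>s]$ is $h^{-1}$-Lipschitz, equals $1$ for $s<-h$,
and is at most $k/s^2$ for $s>0$. By \eqref{conc}, its mean absolute deviation is
at most $\min\{Cd^{-1/4},2k/s^2\}$. Integrating over $s$,
\[\int W_1\big(|X_\theta|,|X_\Theta|\big)\,d\P_{d,k}(\theta)\le
2h+C\sqrt k\,d^{-1/8},\]
where $\Theta$ is a Haar frame independent of $X$. Finally, if $g$ is a standard
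Gaussian vector in $\R^d$, independent of $X$, and $Z$ consists of its first $k$
coordinates, then $X_\Theta$ has the law of $|X|Z/|g|$. As $Z/|g|$ is independent
of $|g|$, this gives $W_1(|X_\Theta|,\sigma|Z|)\le(a+C)\sqrt{k/d}$. Since
$k+6\ge8$, the corollary follows.
\end{proof}

It remains to prove Theorem \ref{random}. The standard facts about Gaussian
matrices and processes used below can be found in \cite{Ver}. The first step is a
sub-Gaussian increment condition along the orbits of the rotation group.

\begin{lemma}\label{increments}
Let $G$ be an $m\times d$ standard Gaussian matrix, $m\ge2$, and let $F$ be
$1$-Lipschitz for the Hilbert--Schmidt norm. Let $R$ be a rotation of $\R^m$ by an
angle $\alpha\in[0,\pi]$ in a two-dimensional plane. Then for all $z\in\R$,
\[\E e^{z(F(RG)-F(G))}\le e^{2\pi\alpha z^2}.\]
\end{lemma}

\begin{proof}
We may assume that $F$ is smooth, that $\alpha>0$, and that $R$ acts on the first
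two coordinates. Let $\Gamma$ be the $3\times d$ matrix consisting of the first two
rows of $G$ and a new independent Gaussian row. Let $n(s)$, $0\le s\le\ell$, be a
unit speed circle on $\s^2$ which starts at $e_3$ and encloses area $\alpha$. Its
length satisfies $\ell^2=\alpha(4\pi-\alpha)$. Let $f_1(s),f_2(s)$ be the parallel
transport of $e_1,e_2$ along this circle, so that $f_j'=-\inprod{f_j}{n'}n$. Let
$G_s$ be $G$ with its first two rows replaced by $f_1(s)^T\Gamma$ and
$f_2(s)^T\Gamma$. By the Gauss--Bonnet theorem, $G_\ell=RG$ if the circle is
suitably oriented.

The derivative of $G_s$ is $-b(s)\,n(s)^T\Gamma$, where $b(s)\in\R^m$ is the unit
column vector $(\inprod{f_1}{n'},\inprod{f_2}{n'},0,\ldots,0)^T$. The row
$n(s)^T\Gamma$ is standard Gaussian and independent of $G_s$. Hence, given $G_s$,
the variable $\frac d{ds}F(G_s)$ is a centered Gaussian of variance at most $1$. By
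Jensen's inequality,
\[\E e^{z(F(G_\ell)-F(G_0))}\le\frac1\ell\int_0^\ell
\E\exp\Big[z\ell\,\tfrac d{ds}F(G_s)\Big]ds\le e^{z^2\ell^2/2}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{random}]
Let $G$ be a $k\times d$ standard Gaussian matrix, and let $\mu$ be the law of
$X/\sqrt d$. We show that for every nonempty compact $S\subseteq B_2^d$, and for a
suitable rotation-invariant measure $\bar\nu$,
\begin{align}
\E\,d_H\big(GS,w(S)B_2^k\big)&\le C\sqrt k,\label{sets}\\
\E\,W_\infty(\nu_G,\bar\nu)&\le C\sqrt{k+\log(2+w)}.\label{measures}
\end{align}
This is enough. The Haar frame $\Theta=(GG^T)^{-1/2}G$ satisfies
$\E\|G-\sqrt d\,\Theta\|_{op}\le C\sqrt k$, so the same bounds hold with
$\sqrt d\,\Theta$ in place of $G$. Both distances in the theorem are
$\sqrt d$-Lipschitz functions of $\theta$, and \eqref{conc} applies.

\smallskip
\noindent{\em Sets.} By the Chevet--Gordon inequality \cite{Gor},
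$\E\max_{x\in S}|Gx|\le w(S)+\sqrt k$. The maximum has variance at most $1$, so
$\E(\max_{x\in S}|Gx|-w(S))_+\le\sqrt k+1$. It remains to show that $GS$ comes close
to every point of the ball. Add an independent Gaussian row to $G$, to form a
$(k+1)\times d$ matrix $\tilde G$, and for $\xi\in\s^k$ let
\[F_\xi(\tilde G)=\dist\big(w(S)\xi,\tilde GS\big).\]
Since $\s^k$ projects onto $B_2^k$, every point of $w(S)B_2^k$ is within
$\sup_\xi F_\xi$ of $GS$. Choosing the point of $S$ at which the first row of
$\tilde G$ is largest, and using the independence of the other rows, gives
$\E F_{e_1}\le1+\sqrt k$. All the $F_\xi$ have the same mean.

If $R$ is a plane rotation taking $\xi'$ to $\xi$, then
$F_{\xi'}(\tilde G)=F_\xi(R\tilde G)$. By Lemma \ref{increments}, the process
$\{F_\xi\}$ has sub-Gaussian increments in the metric $C|\xi-\xi'|^{1/2}$. In this
metric $\s^k$ is covered by $(C/\delta)^{2k+2}$ balls of radius $\delta$, so
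Dudley's entropy bound \cite{Dud} gives $\E\sup_\xi F_\xi\le C\sqrt k$. This proves
\eqref{sets}.

\smallskip
\noindent{\em Measures.} We apply \eqref{sets} to random samples. Let $T_n$ consist
of the first $n$ terms of an independent sequence with law $\mu$, independent of
$G$. Then $w(T_1)=0$ and $w(T_n)\uparrow w$ almost surely. For each integer $j$ with
$1\le j<w$, let $n_j\ge2$ be the least $n$ such that
$\P[w(T_n)\ge j]\ge\frac12$. Let $H_n(G)$ be the expectation of
$d_H(GT_n,w(T_n)B_2^k)$ over the sample only, and put
\[D(G)=\max\Big\{1,\;\max_{x\in T}|Gx|-w,\;H_{n_j}(G),\;H_{n_j-1}(G)
\;:\;1\le j<w\Big\}.\]
This is a maximum of at most $2w+2$ functions of $G$, each of which is $1$-Lipschitz
and has mean at most $C\sqrt k$. By Gaussian concentration,
\[\E D(G)\le C\sqrt{k+\log(2+w)}.\]

Fix $G$, a number $D\ge D(G)$, and an integer $1\le j<w$. By Markov's inequality,
with probability at least $\frac14$ the sample $T_{n_j}$ has $w(T_{n_j})\ge j$ and
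its image is within Hausdorff distance $4D$ of $w(T_{n_j})B_2^k$. In that case the
image meets $y+4DB_2^k$ whenever $|y|\le j$. Therefore
\begin{equation}\label{lower}
\nu_G\big(y+4DB_2^k\big)\ge\frac1{4n_j}\qquad\text{for }|y|\le j.
\end{equation}
In the same way, $GT_{n_j-1}\subseteq(j+4D)B_2^k$ with probability at least
$\frac14$, and so
\begin{equation}\label{upper}
\nu_G\{|y|>j+4D\}\le\frac{\log(4)}{n_j-1}\le\frac3{n_j}.
\end{equation}

We claim that for any two matrices $G,G'$, and $D=\max\{D(G),D(G')\}$,
\begin{equation}\label{two}
W_\infty(\nu_G,\nu_{G'})\le220D.
\end{equation}
Put $s=110D$. First let $U$ be a closed set which misses the open ball of radius $s$
about the origin, with $\nu_G(U)>0$. Let $y$ be a point of
$U\cap\operatorname{supp}(\nu_G)$ of least norm, and let $j$ be the largest integer
less than $|y|-4D$. Then $105D\le j<w$, and $\nu_G(U)\le3/n_j$ by \eqref{upper}. The
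twelve balls of radius $4D$ centered at $(j-9Dl)y/|y|$, for $0\le l\le11$, are
disjoint and lie within distance $s$ of $y$. By \eqref{lower} for $G'$, we conclude
that $\nu_G(U)\le\nu_{G'}(U^s)$. The same holds with $G$ and $G'$ exchanged.

If instead $U$ meets the open ball of radius $s$, then
$\hat U=\{y:\dist(y,U)\ge2s\}$ misses that ball, and $\hat U^s$ misses $U$. Hence
\[\nu_G(U)\le1-\nu_G(\hat U^s)\le1-\nu_{G'}(\hat U)\le\nu_{G'}(U^{2s}).\]
Strassen's theorem now gives \eqref{two}.

Finally, let $\bar\nu$ be the average of $\nu_{G'}$ over a Gaussian matrix $G'$
conditioned on $D(G')\le2\E D(G)$. This event has positive probability and is
invariant under $G'\mapsto RG'$ for $R\in O(k)$, so $\bar\nu$ is rotation-invariant.
Averaging Strassen's condition over $G'$, \eqref{two} yields
\[W_\infty(\nu_G,\bar\nu)\le220\max\{D(G),2\E D(G)\},\]
and \eqref{measures} follows.
\end{proof}

\end{document}
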